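# Unit lattices of number fields are dense in the space of lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every signature, we prove that the logarithmic unit lattices of rings of integers of $S_d$-number fields are dense, up to scaling, in the space of lattices. This was open even for totally real cubic fields. We do so by determining the full unit group in an explicit family of fields, and we show that the shapes equidistribute in this family. We also show that every shape is compatible with full escape of mass for compact diagonal orbits. Finally, the orders of any one real abelian field of degree at least 3 already give a dense set of shapes.

## 1. Introduction

Fix a signature $(r_1,r_2)$. Put $d=r_1+2r_2$, $s=r_1+r_2$ and $r=s-1$, and assume $r\ge2$. Let $d_j=1$ for $j\le r_1$ and $d_j=2$ for $r_1<j\le s$. For a field $K$ of this signature with archimedean places $\sigma_1,\dots,\sigma_s$, real places first, put
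$$\operatorname{Log}\alpha=(d_j\log|\sigma_j\alpha|)_{j=1}^s .$$
By Dirichlet's theorem, the units of an order of $K$ map to a lattice in $\mathfrak a=\{x\in\mathbb R^s:\sum x_j=0\}$. The homothety class of this lattice is its *shape*. It is a point of $\mathcal X\cong \mathrm{SL}_r(\mathbb R)/\mathrm{SL}_r(\mathbb Z)$, which carries the Haar probability measure $\mu$. We write $\operatorname{sh}(K)$ for the shape of $\operatorname{Log}\mathcal O_K^\times$. We do not divide by rotations, so our results imply the corresponding ones for similarity classes, where the order of the places is irrelevant.

### What was known

The question of how these shapes are distributed goes back to Margulis, Gromov and Reznikov (see [DS]). For totally real fields they are the shapes of compact orbits of the positive diagonal group $A$ on $\mathrm{SL}_d(\mathbb R)/\mathrm{SL}_d(\mathbb Z)$.

Shapira [Sh] used Cassels' polynomials $\prod(x-m_i)-1$ to construct compact orbits with full escape of mass. Their shapes converge to one particular lattice. He described understanding the set of all shapes as "a highly non-trivial question with virtually no results".

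Cusick [Cu] and David–Shapira [DS] found curves of limit shapes in the cubic case, and [DS] conjectured density for cubic orders. Corso and Rodriguez Hertz [CR] proved unboundedness for cubic orders. The best previous result is due to Dang, Gargava and Li [DGL1, DGL2]: in each degree, the shapes of *all orders* in all totally real fields are dense.

Their shapes come from suborders of large index, so the method does not apply to the unit groups of the fields themselves. Density for maximal orders was conjectured in the totally real cubic case in [Z+]. It is listed as an open problem in [DGL2], where the authors add that even unboundedness, or nonempty interior of the closure, would be of interest.

### Results

**Theorem A (density).** *For every nonempty open $V\subset\mathcal X$ there is $\delta>0$ such that, for all large $X$, there are at least $X^\delta$ pairwise non-isomorphic fields $K$ of signature $(r_1,r_2)$, with Galois group $S_d$, $|\operatorname{disc}K|\le X$, and $\operatorname{sh}(K)\in V$ for a suitable ordering of the places.*

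The fields are explicit. Consider the open cone
$$\mathcal C=\{y\in\mathbb R^s:\ 0<y_1/d_1<\dots<y_s/d_s\}.$$
For $y\in\mathcal C$ write $b_0=0$, $b_i=y_i/d_i$ and $N=b_s$. For $\eta>0$, let $\mathcal C_\eta$ be the subcone where $b_i-b_{i-1}\ge\eta N$ for all $i$. For $n\in\mathbb Z^s\cap\mathcal C$ and an integer $t\ge2$, put
$$f_{n,t}(x)=\prod_{i=1}^s\bigl(x^{d_i}+t^{n_i}\bigr)-x,\qquad K_{n,t}=\mathbb Q[x]/(f_{n,t})=\mathbb Q[\theta].$$
Set
$$g_i=\theta^{d_i}+t^{n_i},\qquad g^k=\prod_i g_i^{k_i},\qquad L_n=\{k\in\mathbb Z^s:n\cdot k=0\}.$$
We order the real places, and then the complex places, by increasing $|\sigma_j\theta|$.

**Theorem B (fundamental units).** *Fix $t\ge2$ and $\eta>0$. For all $n\in\mathbb Z^s\cap\mathcal C_\eta$ outside finitely many affine hyperplanes, $K=K_{n,t}$ is a field of signature $(r_1,r_2)$ with Galois group $S_d$, and*
$$\mathcal O_K^\times=\mathbb Z[\theta]^\times=\{\pm g^k:k\in L_n\}.\tag{1}$$

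No squarefreeness hypothesis is made, and $\mathbb Z[\theta]$ need not be the maximal order.

**Theorem C (equidistribution).** *Fix $t\ge2$ and a bounded set $D\subset\mathcal C$ of positive measure whose boundary has measure zero. As $T\to\infty$, the conclusion of Theorem B holds for a proportion tending to $1$ of the $n\in\mathbb Z^s\cap TD$. The shapes $\operatorname{sh}(K_{n,t})$, indexed by these $n$, equidistribute in $(\mathcal X,\mu)$.*

For example, the unit lattices of the cubic fields defined by $(x+2^a)(x+2^b)(x+2^c)=x$, with $0<a<b<c\le T$, equidistribute on the modular surface.

The next result extends the full escape of mass in [Sh] from one limit shape to all of them. For non-hexagonal limit shapes, [DS] obtained only partial escape.

**Theorem D.** *Let $r_2=0$ and $\Lambda\in\mathcal X$. There is a sequence of totally real fields $K=\mathbb Q(\theta)$ with $\mathbb Z[\theta]^\times=\mathcal O_K^\times$ and $\operatorname{sh}(K)\to\Lambda$, such that the invariant probability measures on the compact $A$-orbits of the lattices $\mathbb Z[\theta]$ tend to zero.*

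Finally, [DGL2] asks whether the orders of one fixed field already give density. We answer this for many fields.

**Theorem E.** *Let $K$ be totally real of degree $d\ge3$, and suppose Leopoldt's conjecture holds for $K$ at one prime $p$. Then the shapes of the unit groups of the orders of $p$-power index in $\mathcal O_K$ are dense in $\mathcal X$. By Brumer's theorem [Br], this is unconditional for abelian $K$.*

We do not prove equidistribution among all fields ordered by discriminant.

### Method

The $s$ elements $g_i$ are not units, but their divisors are the multiples $n_i$ of a single divisor. So the units they generate are indexed by the orthogonal lattice $L_n$, and orthogonal lattices are known to equidistribute. In degree two, this way of producing units goes back to Shanks and Yamamoto [Ya].

The main task is to prove that there are no other units. The usual comparison of regulator and discriminant is unavailable. We do not control the field discriminant, and our regulators are typically much larger than the known lower bounds. Instead we exclude $\ell$-th roots one prime at a time.

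For large $\ell$ we combine the box principle with linear forms in two logarithms, a device familiar from work of Bombieri and of Bilu–Bugeaud [BB]. For each remaining $\ell$ we treat the generic polynomial and then specialize with the Subspace Theorem, following Corvaja–Zannier [CZ].

### Quoted results

Let $h$ denote the absolute logarithmic Weil height. Implied constants may always depend on $d$. We use Hilbert's irreducibility theorem, in the form that the exceptional integers have density zero, and the following three results.

**(ST) The Subspace Theorem** (Schmidt, Schlickewei; see [BG, Ch. 7]). Let $S\ni\infty$ be a finite set of places of $\mathbb Q$. For each $v\in S$ let $\lambda_{v,1},\dots,\lambda_{v,m}$ be independent linear forms in $m$ variables with algebraic coefficients. For $\varepsilon>0$, the nonzero $\xi\in\mathbb Z^m$ with $\prod_{v,i}|\lambda_{v,i}(\xi)|_v\le\|\xi\|^{-\varepsilon}$ lie in finitely many proper rational subspaces.

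**(LF) Two logarithms** [LMN, Corollaire 2]. Let $\alpha>0$ be algebraic of degree at most $d^2$ and multiplicatively independent of $t$. Let $H\ge\max(1,h(\alpha))$. For integers $\ell\ge1$ and $c$,
$$\log|\ell\log\alpha-c\log t|\ \ge\ -C(d,t)\,H\,\log^2(2+\ell+|c|/H).$$
When $c\log\alpha\le0$, this follows from Liouville's inequality.

**(OL) Orthogonal lattices** (Schmidt [Sc] up to rotation; Marklof [Ma] and Horesh–Karasik [HK] in this form). Consider pairs $(y,\Lambda)$, where $0\ne y\in\mathbb R^s$ and $\Lambda$ is a homothety class of lattices in $y^\perp$. Let $\mu_y$ be the Haar probability measure on the fibre over $y$. Let $D$ be bounded with boundary of measure zero, and let $\Phi$ be bounded and continuous over an open set containing $D$. Then
$$T^{-s}\sum_{0\neq n\in\mathbb Z^s\cap TD}\Phi(n/T,[L_n])\longrightarrow\int_D\!\int\Phi(y,\Lambda)\,d\mu_y(\Lambda)\,dy .$$
The references treat primitive $n$, with a factor $1/\zeta(s)$. Summing over $\gcd(n)$ gives the version stated.

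## 2. Units and their logarithms

Throughout we use the identity $g_1\cdots g_s=\theta$.

**Lemma 1.** *Let $k\in\mathbb Z^s$.*

*(a) $t^{\max(0,-n\cdot k)}g^k\in\mathbb Z[\theta]$. In particular, $g^k\in\mathbb Z[\theta]^\times$ for $k\in L_n$.*

*(b) If $g^k\in\mathbb Q$, then $g^k=\pm1$.*

*Proof.* We work in $\mathbb Z[\theta]\otimes\mathbb Z_p$ for each prime $p$. If $p\nmid t$, then $\theta$ is a unit there, because $f_{n,t}(0)$ is a power of $t$. Hence its factors $g_i$ are units.

If $p\mid t$, then $f_{n,t}\equiv x(x^{d-1}-1)\pmod p$. By Hensel's lemma, $\mathbb Z[\theta]\otimes\mathbb Z_p=\mathbb Z_p\times R$, with $R$ free of rank $d-1$. Here $\theta=(\theta_0,\theta')$, with $0\ne\theta_0\in p\mathbb Z_p$ and $\theta'\in R^\times$. So the $g_i$ are units in $R$.

In the factor $\mathbb Z_p$, all the $g_i$ have positive valuation, and their product is $\theta_0$. Thus $v_p(\theta_0)>v_p(g_i)$. Now $t^{n_i}=g_i-\theta_0^{d_i}$ gives $v_p(g_i)=n_iv_p(t)$. This proves (a).

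A rational $g^k$ is a $p$-adic unit for every $p$, as one sees in the factor $R$ when $p\mid t$. This proves (b). ∎

Introduce variables $z_1,\dots,z_s$, and put
$$w_i=(z_1\cdots z_i)^{-1},\qquad m_i=w_i^{d_i},\qquad F(x)=\prod_i(x^{d_i}+m_i)-x .$$
At the point $z=z(n,t)$ given by $z_i=t^{b_{i-1}-b_i}$, we have $w_i=t^{b_i}$ and $F=f_{n,t}$.

Let $\mathcal P$ be the domain of all series $(z_1\cdots z_s)^{-m}\psi(z_1^{1/q},\dots,z_s^{1/q})$, where $m,q\ge1$ and $\psi$ is a convergent power series with coefficients in $\overline{\mathbb Q}\subset\mathbb C$. Each such series can be evaluated at all sufficiently small positive $z$. Let $\mathcal P_0\subset\mathcal P$ be the subring of finite sums, and let $E$ be its fraction field. Thus
$$E=\bigcup_q\overline{\mathbb Q}(m_1^{1/q},\dots,m_s^{1/q}).$$
Write $\phi\approx\phi'$ if $\phi/\phi'$ is a convergent power series over $\overline{\mathbb Q}$ whose constant term is a root of unity.

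**Lemma 2.** *For each $j$ and each $\zeta$ with $\zeta^{d_j}=-1$, the polynomial $F$ has a root $\Theta=w_jY$, where $Y$ is a convergent power series over $\mathbb Q(\zeta)$ with $Y(0)=\zeta$. It satisfies*
$$\Theta^{d_i}+m_i\approx w_{\max(i,j)}^{d_i}\quad(i\ne j),\qquad \Theta^{d_j}+m_j\approx w_j\prod_{i\ne j}w_{\max(i,j)}^{-d_i}.$$

*Proof.* Divide the equation $F(w_jY)=0$ by $W=\prod_iw_{\max(i,j)}^{d_i}$. It becomes
$$(Y^{d_j}+1)\prod_{i<j}\bigl(Y^{d_i}+(w_i/w_j)^{d_i}\bigr)\prod_{i>j}\bigl(1+(w_j/w_i)^{d_i}Y^{d_i}\bigr)=(w_j/W)\,Y .$$
Every ratio here is a nonconstant monomial in $z$ with nonnegative exponents. At $z=0$, the number $\zeta$ is a simple root. The implicit function theorem gives $Y$.

The estimates for $i\ne j$ are immediate. The last one follows from $\prod_i(\Theta^{d_i}+m_i)=\Theta$. ∎

This gives all the roots $\Theta_1,\dots,\Theta_d\in\mathcal P$ of $F$. For $y\in\mathcal C$, define a symmetric matrix $B(y)$ by
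$$B_{ij}=d_id_j\max(b_i,b_j)\quad(i\ne j),\qquad B_{jj}=y_j-\sum_{i\ne j}B_{ij}.$$
It is linear in $y$, and it has integer entries when $y\in\mathbb Z^s$.

By Lemma 2, if $z=z(n,t)$ is small, then $f_{n,t}$ has $r_1$ real roots and $r_2$ pairs of nonreal roots, all simple. Moreover,
$$\operatorname{Log}g^k=(\log t)\,B(n)k+O(\|k\|\,\|z\|).\tag{2}$$

**Lemma 3.** *For $y\in\mathcal C$, the matrix $B(y)$ is invertible and maps $y^\perp$ onto $\mathfrak a$.*

*Proof.* The coordinates of $B(y)k$ sum to $y\cdot k$, so it suffices to prove injectivity on $y^\perp$. Put $\Sigma=\sum y_i$. For $i\neq j$,
$$B_{ij}=\frac{y_iy_j}{\min(b_i,b_j)}\ge\frac{2y_iy_j}{\Sigma}.$$
If $y\cdot k=0$, then $\sum_{i<j}y_iy_j(k_i-k_j)^2=\Sigma\sum y_ik_i^2$. Hence
$$k^{\mathsf T}B(y)k=\sum_i y_ik_i^2-\sum_{i<j}B_{ij}(k_i-k_j)^2\le-\sum_i y_ik_i^2 .\qquad∎$$

Let $M_{n,t}$ be the linear map of $\mathbb R^s$ with $M_{n,t}k=\operatorname{Log}(g^k)/(N\log t)$ for $k\in\mathbb Z^s$. For $n\in\mathcal C_\eta$ we have $\|z\|\ll t^{-\eta N}$, so (2) gives
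$$M_{n,t}=B(n/N)+O(t^{-\eta N}).\tag{3}$$
Here $n/N$ lies in a compact subset of $\mathcal C$. So if $t^N$ is large in terms of $\eta$, then $M_{n,t}$ is invertible, and the $g_i$ are multiplicatively independent.

Call $(n,t)$ **good** if the following hold.

1. $f_{n,t}$ has Galois group $S_d$.
2. $K_{n,t}$ has signature $(r_1,r_2)$, and the $g_i$ are multiplicatively independent.
3. For every prime $\ell$, the pair is *$\ell$-saturated*: no element $\pm g^k$ with $k\notin\ell\mathbb Z^s$ is an $\ell$-th power in $K_{n,t}$.

**Lemma 4.** *If $(n,t)$ is good, then (1) holds.*

*Proof.* By Lemma 1, $U=\{\pm g^k:k\in L_n\}$ is a subgroup of $\mathbb Z[\theta]^\times$. It has rank $r$, hence finite index in $\mathcal O_K^\times$.

If $U\ne\mathcal O_K^\times$, there are a unit $\beta\notin U$ and a prime $\ell$ with $\beta^\ell=\pm g^k$ and $k\in L_n$. Saturation gives $k=\ell k'$ with $k'\in L_n$. Then $\beta g^{-k'}$ is a root of unity. The field $K$ is not Galois and has no intermediate subfields, so its only roots of unity are $\pm1$. Thus $\beta\in U$, a contradiction. ∎

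## 3. The generic field

**Lemma 5.** *The Galois group of $F$ over $E$ is $S_d$.*

*Proof.* Fix $q$ and put $v_i=m_i^{1/q}$. It suffices to work over $\overline{\mathbb Q}(v_1,\dots,v_s)$. With $R=\prod_{i\ge2}(x^{d_i}+v_i^q)$, we have
$$F=R\,v_1^q+x\,(x^{d_1-1}R-1).$$
As a polynomial in $v_1$, this has coprime coefficients and is Eisenstein at the prime $x$. So $F$ is irreducible in $\overline{\mathbb Q}[x,v_1,\dots,v_s]$, and its Galois group is transitive.

Now specialize $v_2=\dots=v_s=0$. Then $F$ becomes the separable polynomial $xP(x)$, where
$$P=x^e+m_1x^{e-d_1}-1,\qquad e=d-1 .$$
We have $e>d_1$ because $s\ge3$. Also $\gcd(e,d_1)=1$, because $d_1=2$ forces $d$ to be even.

The equation $P=0$ reads $m_1=x^{d_1-e}-x^{d_1}$. Away from its poles $0$ and $\infty$, this rational function has exactly $e$ critical points. They are simple and are given by $x^e=(d_1-e)/d_1$. The critical values $e\,x^{d_1}/(d_1-e)$ are distinct and nonzero. So the monodromy group is transitive and generated by transpositions, and hence equals $S_e$.

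The splitting field of $P$ over $\overline{\mathbb Q}(m_1)$ is unramified at $m_1=0$, whereas $\overline{\mathbb Q}(v_1)$ is totally ramified there. Therefore $P$ still has group $S_e$ over $\overline{\mathbb Q}(v_1)$.

The Galois group of $F$ is thus transitive and contains a full point stabilizer $S_{d-1}$. So it is $S_d$. ∎

**Lemma 6.** *Let $\Theta$ be a root of $F$, and put $G_i=\Theta^{d_i}+m_i$. If $\ell$ is prime and $k\notin\ell\mathbb Z^s$, then $\pm G^k$ is not an $\ell$-th power in $E(\Theta)$.*

*Proof.* The sign is irrelevant, since $\overline{\mathbb Q}\subset E$. We have $\Theta=G_1\cdots G_s$ and
$$m_i=G_iP_i,\qquad\text{where } P_i=1-G_i^{-1}(G_1\cdots G_s)^{d_i}.$$
So the field $\mathcal L=\overline{\mathbb Q}(m_1,\dots,m_s,\Theta)$ equals $\overline{\mathbb Q}(G_1,\dots,G_s)$, and the $G_i$ are algebraically independent.

Each $P_i$ is $1$ minus a monomial that has degree one in some variable, so it is irreducible. The $2s$ irreducible polynomials $G_i,P_i$ are pairwise non-associate.

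Suppose $G^k$ is an $\ell$-th power in $\mathcal L(m_1^{1/q},\dots,m_s^{1/q})$. We may assume $\ell\mid q$. By Kummer theory,
$$G^{kq/\ell}=\lambda^q\prod_i m_i^{a_i}$$
for some $\lambda\in\mathcal L$ and $a_i\in\mathbb Z$. Taking orders at $P_i$ gives $q\mid a_i$. Taking orders at $G_i$ then gives $q\mid k_iq/\ell$, that is, $\ell\mid k_i$ for all $i$. ∎

## 4. Specialization

In this section $t$ and $\eta$ are fixed, $n\in\mathbb Z^s\cap\mathcal C_\eta$, and $z=z(n,t)$. Thus
$$t^{-N}\le z_i\le t^{-\eta N}.\tag{4}$$
Call a set of such $n$ *negligible* if it lies in finitely many rational affine hyperplanes. Finite sets are negligible.

The next lemma is a variant of [CZ, Theorem 1]. We include its proof.

**Lemma 7.** *If $\phi\in\mathcal P\smallsetminus\mathcal P_0$, then the set of $n$ for which $\phi(z)$ is defined and is an integer is negligible.*

*Proof.* Suppose not. Enumerate the rational affine hyperplanes, and choose a sequence of such $n$ whose $j$-th term avoids the first $j$ of them. Along this sequence $N\to\infty$, and every nonzero rational linear form in $n$ tends to infinity in absolute value. Hence
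$$|\log(z^\nu/z^{\nu'})|\to\infty\qquad\text{for all }\nu\ne\nu'\text{ in }\mathbb Q^s.\tag{5}$$
By (4), given $\chi\in\mathcal P$ and $R>0$, truncating $\chi$ at any sufficiently large total degree changes its value by $O(t^{-RN})$.

*Step 1: a nonzero $\chi\in\mathcal P$ cannot vanish along a subsequence.* Take a monomial $z^{\nu_0}$ occurring in $\chi$. By (4), $z^{\nu_0}\ge t^{-R_0N}$ for some $R_0$. Take a truncation that includes this monomial and has error $O(t^{-(R_0+1)N})$. By (5), along a further subsequence, one term of the truncation dominates all the others. That term is $\gg z^{\nu_0}$ in absolute value, so it also dominates the error. Hence $\chi(z)\ne0$ eventually.

*Step 2.* Write $\phi(z)=\sum_{\nu\in I}c_\nu z^\nu+O(t^{-N})$ with $I$ finite. Pass to a subsequence on which $n$ is constant modulo a suitable integer. Then $z^\nu=\kappa_\nu t^{e_\nu}$ for $\nu\in I$, where the $\kappa_\nu$ are fixed nonzero algebraic numbers and the $e_\nu=O(N)$ are integers. For a suitable integer $e=O(N)$, the vector
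$$\xi=(\xi_*,(\xi_\nu)_{\nu\in I})=t^e\,\bigl(\phi(z),(t^{e_\nu})_{\nu\in I}\bigr)$$
is integral, and $\|\xi\|\le t^{O(N)}$.

Apply (ST) with $S=\{\infty\}\cup\{p:p\mid t\}$. Use the coordinate forms at every place, except that at $\infty$ we replace $\xi_*$ by $\xi_*-\sum c_\nu\kappa_\nu\xi_\nu$. Powers of $t$ contribute $1$ to the product over $S$, and $|\phi(z)|_p\le1$. So the double product is $O(t^{-N})$. For a fixed small $\varepsilon>0$, this is eventually at most $\|\xi\|^{-\varepsilon}$.

Hence a fixed nontrivial relation $a_*\xi_*+\sum a_\nu\xi_\nu=0$ holds along a subsequence. The series $\chi=a_*\phi+\sum a_\nu\kappa_\nu^{-1}z^\nu$ then vanishes along that subsequence. But $\chi\neq0$, because $\phi\notin\mathcal P_0$. This contradicts Step 1. ∎

**Proposition 8.** *The following sets are negligible:*

*(a) the set of $n$ for which $f_{n,t}$ does not have Galois group $S_d$;*

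*(b) for each fixed prime $\ell$, the set of $n$ for which $K_{n,t}$ is a field and $(n,t)$ is not $\ell$-saturated.*

*Proof.* We may assume $N$ is large. The roots of $f_{n,t}$ are then the distinct numbers $\Theta_a(z)$.

(a) For a proper subgroup $\Gamma<S_d$, consider the polynomial
$$\prod_{\gamma\in\Gamma}\Bigl(X_0-\sum_{a=1}^d X_a\Theta_{\gamma(a)}\Bigr)\in\mathcal P[X_0,\dots,X_d].$$
A permutation of the roots outside $\Gamma$ does not preserve its set of linear factors. By Lemma 5, some coefficient $\phi_\Gamma$ therefore lies outside $E$.

If the Galois group of $f_{n,t}$ is $\Gamma$, then $\phi_\Gamma(z)$ is a rational algebraic integer. Apply Lemma 7 to each of the finitely many $\phi_\Gamma$.

(b) Suppose $\beta^\ell=\pm g^k$ with $\beta\in K_{n,t}$ and $k\notin\ell\mathbb Z^s$. We may assume $0\le k_i<\ell$. Then $\beta$ is an algebraic integer, and there are finitely many choices for $k$ and the sign.

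By Lemma 2, each series $\pm\prod_i(\Theta_a^{d_i}+m_i)^{k_i}$ is a monomial times an invertible power series. So it has $\ell$ distinct $\ell$-th roots in $\mathcal P$. For one of these roots $Y_a$, the conjugate of $\beta$ corresponding to $\Theta_a(z)$ equals $Y_a(z)$. There are finitely many possible tuples $(Y_1,\dots,Y_d)$, so fix one. Put
$$\phi_e=\sum_{a=1}^dY_a\Theta_a^e\qquad(0\le e<d).$$
Then $\phi_e(z)=\operatorname{Tr}(\beta\theta^e)\in\mathbb Z$. By Lemma 7, it suffices to show that some $\phi_e\notin E$.

Suppose all $\phi_e$ lie in $E$. By nondegeneracy of the trace form, there is $Q\in E[x]$ with $\sum_aQ(\Theta_a)\Theta_a^e=\phi_e$ for $0\le e<d$. Inverting the Vandermonde matrix gives $Y_1=Q(\Theta_1)\in E(\Theta_1)$. This contradicts Lemma 6. ∎

## 5. Large primes, and the proof of Theorem B

**Lemma 9.** *Suppose $(n,t)$ satisfies conditions 1 and 2 but is not $\ell$-saturated. Then there are $\beta\in K_{n,t}$ and $0\ne k\in\mathbb Z^s$ with*
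$$\beta^\ell=\pm g^k,\qquad\|k\|_\infty\le2\ell^{1-1/s},\qquad h(\beta)\ll\ell^{-1/s}N\log t .$$
*The implied constant depends only on $d$. No power $\beta^a$ with $a\ne0$ is rational.*

*Proof.* Let $\beta_0^\ell=\pm g^{k_0}$ with $k_0\notin\ell\mathbb Z^s$. Put $Q=\lceil\ell^{1/s}\rceil-1$, so that $Q^s<\ell$ and $Q\ge\ell^{1/s}/2$.

Divide $\mathbb R^s/\mathbb Z^s$ into $Q^s$ cubes of side $1/Q$. Two of the points $jk_0/\ell$, for $0\le j<\ell$, lie in the same cube. So for some $0<j<\ell$ we have $jk_0=k+\ell k'$, with $k,k'\in\mathbb Z^s$ and $\|k\|_\infty\le\ell/Q$. Here $k\ne0$, since $\ell$ is prime. Take $\beta=\beta_0^jg^{-k'}$.

The $g_i$ are algebraic integers whose conjugates have size at most $t^{O(N)}$. So $h(g_i)\ll N\log t$, and the height bound follows.

If $\beta^a\in\mathbb Q$, then $g^{ak}=\pm1$ by Lemma 1(b). Independence then forces $a=0$. ∎

**Proposition 10.** *There is $\ell_0=\ell_0(t,\eta)$ with the following property. If $n\in\mathbb Z^s\cap\mathcal C_\eta$ has $N$ large and $(n,t)$ satisfies conditions 1 and 2, then $(n,t)$ is $\ell$-saturated for all primes $\ell>\ell_0$.*

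*Proof.* Implied constants here may depend on $t$. Suppose $\ell$-saturation fails. Take $\beta$ and $k$ from Lemma 9, and put $\alpha=|\sigma_1\beta|^2$. This number has degree at most $d^2$ and height at most $2h(\beta)$.

We claim that $\alpha^a\notin\mathbb Q$ for $a\ne0$. If $\sigma_1$ is real, this follows from Lemma 9. Otherwise $\alpha^a=\gamma_1\gamma_2$, where $\gamma_1,\dots,\gamma_d$ are the images of $\beta^a$ under the $d$ embeddings, suitably numbered. If this product were rational, the action of $S_d$ would make all products $\gamma_i\gamma_j$ with $i\ne j$ equal. Since $d\ge3$, all the $\gamma_i$ would then be equal, giving $\beta^a\in\mathbb Q$. This contradicts Lemma 9. So $\alpha$ and $t$ are multiplicatively independent.

Put $c=(2/d_1)(B(n)k)_1$. This is an integer with $|c|\ll\ell^{1-1/s}N$. By (2),
$$|\ell\log\alpha-c\log t|\ll\ell\,t^{-\eta N}.\tag{6}$$

Since $\beta$ is not a root of unity and has degree at most $d$, we have $h(\beta)\gg1$. Hence $\ell^{-1/s}N\gg1$. So in (LF) we may take $H=C\ell^{-1/s}N$ for a suitable constant $C$, and then $|c|/H\ll\ell$. Comparing (LF) with (6) gives
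$$\eta N\ll\log\ell+H\log^2\ell\ll\ell^{-1/s}N\log^2\ell .$$
After cancelling $N$, this bounds $\ell$. ∎

**Proof of Theorem B.** Condition 1 holds outside a negligible set, by Proposition 8(a). Condition 2 holds for large $N$, by §2. Condition 3 follows from Proposition 10 for $\ell>\ell_0$. For the finitely many $\ell\le\ell_0$, it holds outside a negligible set by Proposition 8(b).

Thus $(n,t)$ is good outside a negligible set, and Lemma 4 applies. ∎

## 6. Proof of Theorem C

The number of integer points in $T(D\smallsetminus\mathcal C_\eta)$ is $O_D(\eta T^s+T^{s-1})$. A negligible set has $O(T^{s-1})$ points in $TD$. Letting $T\to\infty$ and then $\eta\to0$, we see that $(n,t)$ is good for a proportion tending to $1$ of the $n\in\mathbb Z^s\cap TD$.

Define the *model shape*
$$\Lambda_n=[B(n)L_n]\in\mathcal X.$$
For $\varphi\in C_c(\mathcal X)$, apply (OL) to $\Phi(y,\Lambda)=\varphi(B(y)\Lambda)$. By Lemma 3, $B(y)$ restricts to a linear isomorphism $y^\perp\to\mathfrak a$, so it carries $\mu_y$ to $\mu$. The inner integral in (OL) is therefore $\int\varphi\,d\mu$ for every $y$. Hence the $\Lambda_n$, for $n\in\mathbb Z^s\cap TD$, equidistribute.

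For good $(n,t)$, formula (1) gives
$$\operatorname{sh}(K_{n,t})=[M_{n,t}L_n]=\rho_{n,t}\,\Lambda_n,\qquad\text{where }\rho_{n,t}=M_{n,t}B(n/N)^{-1}.\tag{7}$$
The map $\rho_{n,t}$ preserves $\mathfrak a$, because both $M_{n,t}$ and $B(n/N)$ send $n^\perp$ onto $\mathfrak a$. By (3), $\rho_{n,t}=I+O_\eta(t^{-\eta N})$ for $n\in\mathcal C_\eta$.

By uniform continuity, $\varphi(\operatorname{sh}(K_{n,t}))-\varphi(\Lambda_n)\to0$ as $N\to\infty$ in $\mathcal C_\eta$. Averaging over $n$, and then letting $\eta\to0$, proves the theorem. ∎

## 7. Proof of Theorem A

Density already follows from Theorem C. To count fields, we fix $n$ and vary $t$.

By §6, we can choose $n$ such that $(n,2)$ is good and $\Lambda_n\in V$. Constants may now depend on $n$. Condition 2 holds for all large $t$. By (7), $\operatorname{sh}(K_{n,t})\in V$ whenever $t$ is large and $(n,t)$ is good. We show that $(n,t)$ is good for all but $o(T)$ of the integers $t\le T$.

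**Galois group.** Let $\tau$ be an indeterminate. The Galois group of $f_{n,\tau}$ over $\mathbb Q(\tau)$ contains that of $f_{n,2}$, so it is $S_d$. By Hilbert's theorem, condition 1 holds for all but $o(T)$ values $t\le T$. From now on we consider only $t$ satisfying conditions 1 and 2.

**Each field occurs $O((\log T)^r)$ times.** Fix $0\ne k\in L_n$. The unit $g^k\in K_{n,t}$ has height $\asymp\log t$ for large $t$. The coefficients of its characteristic polynomial are rational functions of $t$, and by the height estimate they are not all constant. So each characteristic polynomial occurs for $O(1)$ values of $t$.

In any field of degree $d$, the nonzero vectors of the unit lattice have length $\gg1$. So the field has $O((\log T)^r)$ units of height $O(\log T)$. The claim follows.

**Large primes.** Suppose $t\le T$ and $(n,t)$ is not $\ell$-saturated for some $\ell>\ell_1$. Lemma 9 gives an irrational $\beta\in K_{n,t}$ with $h(\beta)\ll\ell_1^{-1/s}\log T$. Since there are no intermediate fields, $K_{n,t}=\mathbb Q(\beta)$.

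There are $O(e^{d(d+1)H})$ algebraic numbers of degree $d$ and height at most $H$. For a large fixed $\ell_1$, this leaves $O(T^{1/2})$ possible fields. These account for $O(T^{1/2}(\log T)^r)$ values of $t$.

**Small primes.** Fix $\ell\le\ell_1$, a sign, and $0\ne k\in\{0,\dots,\ell-1\}^s$. We claim that $\pm g^k$ is not an $\ell$-th power in the field $\mathbb Q(\tau)[x]/(f_{n,\tau})$.

Indeed, an $\ell$-th root would be integral over $\mathbb Q[\tau]$. Its coordinates in the power basis would then have denominators dividing $\operatorname{disc}f_{n,\tau}$, which does not vanish at $\tau=2$. Setting $\tau=2$ would contradict the goodness of $(n,2)$.

Since $\ell$ is prime, $Y^\ell\mp g^k$ is therefore irreducible over that field. By Hilbert's theorem, $K_{n,t}[Y]/(Y^\ell\mp g^k)$ is a field for all but $o(T)$ values $t\le T$. For these $t$, the element $\pm g^k$ is not an $\ell$-th power.

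**Conclusion.** The pair $(n,t)$ is good for $(1-o(1))T$ values $t\le T$. These give $\gg T/(\log T)^r$ pairwise non-isomorphic fields with shape in $V$. Their discriminants divide $\operatorname{disc}f_{n,t}$, so they are at most $T^{O(1)}$ in absolute value. ∎

## 8. Proof of Theorem D

Here $s=d$ and $t=2$. Apply Theorem C to small balls in $\mathcal C$ approaching $\mathbf 1=(1,\dots,1)$. We obtain a sequence of $n$ with $(n,2)$ good and
$$n/N\to\mathbf 1,\qquad z(n,2)\to0,\qquad\operatorname{sh}(K_{n,2})\to\Lambda .$$
By (2), $M_{n,2}\to J-(d-1)I$, where $J$ is the all-ones matrix.

By Lemma 2, the lattice $\mathbb Z[\theta]\subset\mathbb R^d$ has covolume
$$\prod_{i<j}|\sigma_i\theta-\sigma_j\theta|=2^{N(d(d-1)/2+o(1))}.$$
Let $\Delta_n$ be its unimodular rescaling.

Parametrize $A$ by $a(x)=\exp\operatorname{diag}(N\log2\cdot M_{n,2}\,x)$, for $x\in n^\perp$. By (1), the length of a shortest vector of $a(x)\Delta_n$ is a function on the subtorus
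$$\mathbb T_n=n^\perp/L_n\subset\mathbb R^d/\mathbb Z^d .$$
By Mahler's criterion, it suffices to show that this function tends to $0$ in Haar measure on $\mathbb T_n$.

The annihilator of $\mathbb T_n$ is generated by the primitive vector parallel to $n$. This vector has distinct coordinates whose ratios tend to $1$, so its norm tends to infinity. Hence Haar measure on $\mathbb T_n$ converges to Lebesgue measure on $\mathbb R^d/\mathbb Z^d$.

By Lemma 1, $2^{\max(0,-n\cdot k)}g^k\in\mathbb Z[\theta]$ for every $k\in\mathbb Z^d$. Note that $n\cdot k=n\cdot(x+k)$. So the corresponding vector of $a(x)\Delta_n$ has sup norm
$$2^{N\left(\Psi(x+k)-\frac{d-1}2+o(1)\right)},\qquad \Psi(u)=\max\Bigl(0,\sum_i u_i\Bigr)-(d-1)\min_iu_i,\tag{8}$$
uniformly for bounded $x+k$.

We claim that almost every class in $\mathbb R^d/\mathbb Z^d$ has a representative with $\Psi<(d-1)/2$. Start from the representative in $[0,1)^d$, and repeatedly subtract $1$ from a largest coordinate until the sum of the coordinates is at most $0$. After relabelling, we get a representative $u$ with
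$$u_1\le\dots\le u_d\le u_1+1,\qquad S=\sum_i u_i\in(-1,0].$$
Let $u^{(m)}$ be obtained by adding $1$ to the first $m$ coordinates of $u$. Then
$$\Psi(u^{(0)})=-(d-1)u_1,\qquad\Psi(u^{(m)})=S+m-(d-1)u_{m+1}\quad(1\le m<d).$$
These $d$ numbers sum to $d(d-1)/2$. So one of them is less than $(d-1)/2$, unless they all equal $(d-1)/2$. That would force $u_1=-1/2$, which happens only on a null set of classes. The claim follows.

Let $W_\varepsilon$ be the image in $\mathbb R^d/\mathbb Z^d$ of the set
$$\{u:\|u\|<1/\varepsilon,\ \Psi(u)<(d-1)/2-\varepsilon\}.$$
It is open, and its Lebesgue measure tends to $1$ as $\varepsilon\to0$. The lower limit of its Haar measure in $\mathbb T_n$ is at least its Lebesgue measure. By (8), far enough along the sequence, $a(x)\Delta_n$ has a nonzero vector of norm at most $2^{-\varepsilon N/2}$ for every $x\in\mathbb T_n\cap W_\varepsilon$. Since $N\to\infty$, the theorem follows. ∎

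## 9. Proof of Theorem E

Put $K_p=K\otimes\mathbb Q_p$, $\mathcal O_p=\mathcal O_K\otimes\mathbb Z_p$ and $U=(\mathbb Z+p^2\mathcal O_K)^\times$. Write each $u\in U$ as $cv$, with $c\in\mathbb Z_p^\times$ and $v\in1+p^2\mathcal O_p$. Let $\lambda(u)$ be the class of $\log v$ in $K_p/\mathbb Q_p$. This is a well-defined homomorphism on $U/\{\pm1\}$. Leopoldt's conjecture at $p$ says that it sends a $\mathbb Z$-basis of $U/\{\pm1\}$ to a $\mathbb Q_p$-basis of $K_p/\mathbb Q_p$.

Let $\Gamma\le U/\{\pm1\}$ have $p$-power index. Choose a full $\mathbb Z_p$-lattice $I_0\subset K_p$ whose image in $K_p/\mathbb Q_p$ is $\mathbb Z_p\lambda(\Gamma)$. For large $m$, the lattice $I=p^mI_0$ satisfies
$$I\subset p^2\mathcal O_p,\qquad I\cdot I\subset p^2I .$$
Then $\mathbb Z_p+I$ is a ring, and $\exp$ and $\log$ are inverse bijections between $I$ and $1+I$. The ring
$$\mathcal O=\mathcal O_K\cap(\mathbb Z_p+I)$$
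is an order of $p$-power index, and $\mathcal O^\times=U\cap\mathcal O$.

We claim that $u\in U$ lies in $\mathcal O$ if and only if $\lambda(u)\in p^m\mathbb Z_p\lambda(\Gamma)$. If $u\in\mathcal O$, then $u\in\mathbb Z_p^\times(1+I)$, so $\lambda(u)$ lies in the image of $I$. Conversely, suppose $\log v=a+i$ with $a\in\mathbb Q_p$ and $i\in I$. Then $a\in p^2\mathbb Z_p$, so $u=c\exp(a)\exp(i)\in\mathbb Z_p+I$. This proves the claim.

By the Leopoldt hypothesis, and since $\Gamma$ has $p$-power index, the claim says that $\mathcal O^\times/\{\pm1\}=\Gamma^{p^m}$. So $\mathcal O^\times$ has the same shape as $\Gamma$.

As $\Gamma$ varies, these shapes include all points $g\gamma\,\mathrm{SL}_r(\mathbb Z)$ with $\gamma\in\mathrm{SL}_r(\mathbb Z[1/p])$, where $g$ represents the shape of $U$. These points are dense, because $\mathrm{SL}_r(\mathbb Z[1/p])$ is dense in $\mathrm{SL}_r(\mathbb R)$. ∎
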